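# The first selection lemma holds with an exponential constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bárány proved that for every finite set in $\mathbb R^d$ some point lies in a fraction $b_d>0$ of the simplices that the set spans. The known bounds on the best constant were $e^{-O(d\log d)}\le b_d\le e^{-\Omega(d)}$. We prove that $b_d=e^{-\Theta(d)}$, and that this remains true when the vertices are drawn from $d+1$ different measures. The main tool is a sparse Santaló inequality, derived from Lehec's form of the Yao–Yao partition theorem. For a single measure we come within a factor $2^{d+1}$ of the value conjectured by Bukh, Matoušek and Nivasch. We also show that the constant in Pach's selection theorem is $d^{-d/2}e^{O(d)}$. The previous lower bound was $2^{-O(d^2\log d)}$.

## 1. Introduction

Throughout, $d\ge1$ and
$$n=d+1,\qquad \beta=\frac{n!}{n^n}\ge e^{-d}.$$
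We write $\omega_d$ for the volume of the unit ball $B\subset\mathbb R^d$, and $\operatorname{pos}$ for the set of nonnegative linear combinations. Simplices are closed.

### The first selection lemma

Let $b_d$ be the largest constant such that, for every set of $N\ge n$ points in $\mathbb R^d$, some point of $\mathbb R^d$ lies in the convex hulls of at least $b_d\binom Nn$ of its $n$-element subsets.

Boros and Füredi [6] proved $b_2\ge 2/9$, and Bárány [3] proved $b_d\ge n^{-d}$. Bukh, Matoušek and Nivasch [7] proved
$$b_d\le \beta=e^{-(1+o(1))d}$$
and conjectured equality; see also the survey [4]. Gromov [11] proved by a topological method that
$$b_d\ge \frac{2d}{(d+1)(d+1)!}. \tag{1}$$
The refinements of Matoušek and Wagner [19] and of Král', Mach and Sereni [16] are, to my knowledge, the best previous lower bounds. They are still of order $e^{-(1+o(1))d\log d}$.

In the colourful version, the vertices are drawn from different measures. There Karasev [14] obtained the constant $1/(d+1)!$, and Jiang [13] obtained the constant in (1). In both versions it was unknown whether the decay is exponential or superexponential. We settle this.

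**Theorem 1.** Let $x_1,\dots,x_n$ be independent random points in $\mathbb R^d$ with arbitrary Borel laws. There is $p\in\mathbb R^d$ such that
$$\mathbb P\big(p\in\operatorname{conv}(x_1,\dots,x_n)\big)\ge 35^{-n}.$$

**Theorem 2.** If the $x_i$ have the same law, then $35^{-n}$ can be replaced by $2^{-n}\beta$. Consequently
$$2^{-(d+1)}\,\frac{(d+1)!}{(d+1)^{d+1}}\ \le\ b_d\ \le\ \frac{(d+1)!}{(d+1)^{d+1}}.$$

The upper bound is that of [7]. The lower bound exceeds (1) for every $d\ge10$, and the ratio grows like $d^{(1-o(1))d}$. The exact conjecture $b_d=\beta$ is not proved here.

Fox, Gromov, Lafforgue, Naor and Pach [9] showed that the best asymptotic overlap number of bounded-degree $n$-uniform hypergraphs equals that of the complete ones. This number is therefore also $e^{-\Theta(d)}$.

### Pach's selection theorem

Let $c_d$ be the supremum of the constants $c$ with the following property. For all $N$-element sets $X_1,\dots,X_n\subset\mathbb R^d$ there are subsets $Y_i\subset X_i$ with $|Y_i|\ge cN$ and a point lying in $\operatorname{conv}(y_1,\dots,y_n)$ for *every* choice of $y_i\in Y_i$.

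Pach [21] proved that $c_d>0$. The best previous bounds known to me are
$$2^{-O(d^2\log d)}\le c_d\le e^{-(1/2-o(1))d\log d}.$$
The lower bound is due to Fox, Pach and Suk [10]. The upper bound is due to Karasev, Kynčl, Paták, Patáková and Tancer [15], whose proof gives $c_d^{1/d}=O(\sqrt{\log d/d})$. We improve both and obtain $c_d^{1/d}=\Theta(d^{-1/2})$.

**Theorem 3.** For every $d\ge1$,
$$\frac1{9n}\Big(\frac1{57\sqrt d}\Big)^{d}\ \le\ c_d\ \le\ \sqrt n\,\Big(\frac{2e}{\pi d}\Big)^{d/2}.$$

The upper bound rests on an estimate for solid angles. The solid angle of a cone $C$ with apex $0$ is $\operatorname{vol}(C\cap B)/\omega_d$.

**Theorem 4.** The geometric mean of the solid angles at the vertices of any $d$-simplex is at most
$$R_d=\frac{\sqrt n\,(d/n)^{d/2}}{d!\,\omega_d}.$$

It is asked in [15] whether the regular simplex maximizes the smallest solid angle; see [1] for low dimensions. By Rogers' formula, quoted in [15], the regular simplex has solid angle $(1+o(1))\frac{\sqrt n}{\sqrt2\,e}\big(\frac{e}{2\pi d}\big)^{d/2}$. By Stirling's formula, Theorem 4 is thus sharp up to a factor $\sqrt e+o(1)$. The bound in [15] loses a factor $(\log d)^{\Theta(d)}$.

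### Method

We lift the points to unit vectors $u_1,\dots,u_n\in\mathbb R^n$, so that simplices become cones. After a linear change of coordinates, $\mathbb E\det(u_1,\dots,u_n)^2\ge e^{-n}$. We then find one probability density that gives the random cone an expected mass of at least $e^{-O(n)}$. Averaging produces the heavily covered point.

The difficulty is that the determinant may be large only on an exponentially rare event. The density must still be large at the random point $\sum\lambda_iu_i$ on that event. The Yao–Yao partition supplies such a density, because it reduces the required tail estimate to a union bound over only $2^n$ linear functionals.

Theorem 2 and the lower bound in Theorem 3 use the same change of coordinates but not the partition. They use an explicit Gaussian density and a tiling argument, respectively.

## 2. A sparse Santaló inequality

We use Lehec's extension of the theorem of Yao and Yao [23]. See [17, Theorem 3, formula (2) and Proposition 4].

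**Yao–Yao theorem.** Let $m$ be a finite Borel measure on $\mathbb R^n$ that is symmetric about $0$ and vanishes on affine hyperplanes. Then $\mathbb R^n$ is a union of $2^n$ cones with disjoint interiors such that:

- each cone is the positive hull of a basis;
- each cone has measure $2^{-n}m(\mathbb R^n)$;
- every closed half-space containing $0$ contains one of the cones.

Ball's functional Santaló inequality [2] states that $\int e^{-\Phi}\int e^{-\Phi^*}\le(2\pi)^n$ for even convex $\Phi$, where $\Phi^*$ is the Legendre transform. Lehec [18] proved such inequalities by integrating over Yao–Yao cones and their duals; see also [20]. We use his idea to show that, at the cost of a larger constant, the supremum defining $\Phi^*$ can be restricted to $2^n$ points.

**Lemma 5.** Let $\Phi:\mathbb R^n\to\mathbb R$ be even and convex, with $Z=\int e^{-\Phi}<\infty$. There is a set $\Theta$ of at most $2^n$ points such that the function
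$$G(x)=\max_{\theta\in\Theta}\big(\langle\theta,x\rangle-\Phi(\theta)\big)$$
satisfies $\int e^{-G}\le(4e)^n/Z$.

*Proof.* A convex function with $Z<\infty$ grows at least linearly. Hence $|\theta|$ and $\Phi(\theta)$ are integrable with respect to $e^{-\Phi(\theta)}d\theta$. Take a Yao–Yao partition for this measure.

Let $A=\operatorname{pos}(v_1,\dots,v_n)$ be one of the cones, with generators scaled so that $|\det(v_1,\dots,v_n)|=1$. Let $\mathbb E_A$ denote expectation under the probability density $2^nZ^{-1}e^{-\Phi}\mathbf 1_A$. Write $\theta=\sum s_jv_j$, and put
$$a_j=\mathbb E_As_j>0,\qquad \theta_A=\mathbb E_A\theta=\sum_j a_jv_j.$$
Jensen's inequality, applied to the exponential and then to $\Phi$, gives
$$\prod_ja_j=\int_Ae^{-\sum s_j/a_j}\,d\theta
=2^{-n}Z\;\mathbb E_A\,e^{\Phi(\theta)-\sum s_j/a_j}
\ge 2^{-n}Z\,e^{\Phi(\theta_A)-n}.$$

Let $\Theta$ consist of the points $\theta_A$. On the dual cone $A^*=\{x:\langle x,v_j\rangle\ge0\text{ for all }j\}$, use the coordinates $\langle x,v_j\rangle$, which preserve volume. We obtain
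$$\int_{A^*}e^{-G}\le e^{\Phi(\theta_A)}\int_{A^*}e^{-\langle\theta_A,x\rangle}\,dx
=\frac{e^{\Phi(\theta_A)}}{\prod_ja_j}\le\frac{(2e)^n}{Z}.$$
For each $x\neq0$, the half-space $\{\theta:\langle\theta,x\rangle\ge0\}$ contains some $A$, and then $x\in A^*$. So the $2^n$ dual cones cover $\mathbb R^n$. Summing over them proves the lemma. ∎

**Proposition 6.** Let $X$ be a bounded random vector in $\mathbb R^n$ that is not supported on an affine hyperplane. Put $\Lambda(\theta)=\log\mathbb Ee^{\langle\theta,X\rangle}$, and let $g$ be a centred Gaussian vector with covariance $2I$. There is a positive probability density $\rho$ on $\mathbb R^n$ such that
$$\mathbb E\,\rho(X)^{-2}\le\Big(\frac{32e}{\pi}\Big)^n e^{2\,\mathbb E\Lambda(g)}.$$

*Proof.* Translating $X$ does not change $\mathbb E\Lambda(g)$, so we may assume $\mathbb EX=0$. Then $\Lambda$ is convex, $\Lambda(0)=0$, and $\Lambda(\theta)>0$ for $\theta\ne0$. Hence
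$$\Psi(\theta)=\Lambda(\theta)+\Lambda(-\theta)$$
is even and convex, grows at least linearly, and satisfies $\Psi\ge\Lambda$.

Apply Lemma 5 to $\Phi(\theta)=\frac12\Psi(2\theta)$, and put $\rho=e^{-G}/\int e^{-G}$. Bounding the maximum by a sum,
$$\mathbb Ee^{2G(X)}\le\sum_{\theta\in\Theta}e^{\Lambda(2\theta)-\Psi(2\theta)}\le2^n.$$
Therefore $\mathbb E\rho(X)^{-2}\le 2^n(4e)^{2n}Z^{-2}$.

Let $\varphi$ be the density of $g$, so that $-\mathbb E\log\varphi(g)=\frac n2\log(4\pi e)$. By Jensen's inequality and the symmetry of $g$,
$$Z=2^{-n}\int e^{-\Psi/2}=2^{-n}\,\mathbb E\,\frac{e^{-\Psi(g)/2}}{\varphi(g)}\ge(\pi e)^{n/2}e^{-\mathbb E\Lambda(g)}.$$
Substituting this bound proves the proposition. ∎

## 3. From simplices to balanced cones

In this section $x_1,\dots,x_n$ are independent and have absolutely continuous laws. For $T\in GL_n(\mathbb R)$ define
$$u(x)=\frac{T(x,1)}{|T(x,1)|}\in S^{n-1}\qquad(x\in\mathbb R^d).$$

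**Observation 7.** If $q\ne0$ lies in $\operatorname{pos}(u(y_1),\dots,u(y_n))$, then $T^{-1}q=t(p,1)$ with $t>0$ and $p\in\operatorname{conv}(y_1,\dots,y_n)$. The point $p$ depends only on $q$ and $T$.

Indeed, $T^{-1}q$ is a nonzero nonnegative combination of the vectors $(y_i,1)$.

The next lemma is the radial isotropic position of Tyler [22], Barthe [5] and Forster [8]. We include the standard proof.

**Lemma 8.** One can choose $T$ so that $\sum_{i=1}^n\mathbb E\,u(x_i)u(x_i)^{\top}=I$.

*Proof.* Let $\sigma$ be the average of the laws of $(x_i,1)/|(x_i,1)|$. It vanishes on linear hyperplanes. By compactness of the sphere, there is $\delta\in(0,1)$ such that
$$\sigma\{z:|\langle z,w\rangle|<\delta\}\le\frac1{2n}\quad\text{for every unit vector }w.$$

For $T\in SL_n(\mathbb R)$ put $J(T)=\int\log|Tz|\,d\sigma(z)$ and $s=\|T\|\ge1$. We have $|Tz|\ge s^{1-n}$ for every unit vector $z$. Taking $w$ to be a top right singular vector of $T$, we also have $|Tz|\ge\delta s$ outside a set of measure at most $1/(2n)$. Thus $J(T)\ge\log\delta+\frac12\log s$, and $J$ attains its minimum at some $T$.

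Differentiate $J(e^{tH}T)$ at $t=0$. This gives $\sum_i\mathbb E\langle Hu(x_i),u(x_i)\rangle=0$ for every symmetric $H$ of trace zero. So the matrix in the statement is scalar, and its trace is $n$. ∎

Fix this $T$. Write $u_i=u(x_i)$, let $U$ be the matrix with columns $u_i$, and put
$$D=|\det U|,\qquad \operatorname{pos}U=\operatorname{pos}(u_1,\dots,u_n).$$
Almost surely $0<D\le1$.

We use the following theorem of Gurvits [12]. If $M_1,\dots,M_n$ are positive semidefinite $n\times n$ matrices of trace $1$ with $\sum M_i=I$, then the coefficient of $t_1\cdots t_n$ in $\det(\sum t_iM_i)$ is at least $n!/n^n$.

This coefficient is linear in each $M_i$, and it equals $D^2$ when $M_i=u_iu_i^\top$. By independence, it equals $\mathbb ED^2$ when $M_i=\mathbb Eu_iu_i^\top$. Hence
$$\mathbb ED^2\ge\beta. \tag{2}$$

## 4. Proofs of Theorems 1 and 2

### Reduction to absolutely continuous laws

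Suppose that a bound $b>0$ holds for absolutely continuous laws. Apply it to $x_i+\varepsilon g_i$, where the $g_i$ are independent standard Gaussian vectors, and call the resulting point $p_\varepsilon$. Equal laws remain equal under this perturbation.

There is a fixed ball that, for each $\varepsilon\le1$, contains all the perturbed points with probability greater than $1-b$. This ball contains $p_\varepsilon$. So $p_{\varepsilon_k}\to p$ along some sequence $\varepsilon_k\to0$.

If $p_{\varepsilon_k}\in\operatorname{conv}(x_1+\varepsilon_kg_1,\dots,x_n+\varepsilon_kg_n)$ for infinitely many $k$, then $p\in\operatorname{conv}(x_1,\dots,x_n)$. By the reverse Fatou lemma, this happens with probability at least $b$. We may therefore work in the setting of Section 3.

### Proof of Theorem 1

Let $\lambda$ be uniform on $[0,1]^n$ and independent of $U$. Put $X=U\lambda=\sum\lambda_iu_i$. This vector is bounded and is not supported on a hyperplane. Its summands are independent and the $u_i$ are unit vectors, so Jensen's inequality gives
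$$\mathbb E\Lambda(g)=\sum_i\mathbb E_g\log\mathbb E_{\lambda_i,u_i}e^{\lambda_i\langle g,u_i\rangle}\le n\log\kappa,
\qquad \kappa=\int_0^1e^{t^2}dt<1.47.$$
Let $\rho$ be the density from Proposition 6.

For fixed $U$, a change of variables gives $\int_{\operatorname{pos}U}\rho\ge D\int_{[0,1]^n}\rho(U\lambda)\,d\lambda$. Taking expectations,
$$\int\rho(q)\,\mathbb P(q\in\operatorname{pos}U)\,dq\ \ge\ \mathbb E\big[D\rho(X)\big]. \tag{3}$$
By (2), the bound $D\le1$ and Hölder's inequality,
$$e^{-n}\le\mathbb ED^{2/3}\le\big(\mathbb E[D\rho(X)]\big)^{2/3}\big(\mathbb E\rho(X)^{-2}\big)^{1/3}.$$
It follows that
$$\mathbb E[D\rho(X)]\ge e^{-3n/2}\Big(\frac{32e}\pi\Big)^{-n/2}\kappa^{-n}
=\Big(e^2\kappa\sqrt{32/\pi}\Big)^{-n}\ge35^{-n}.$$
By (3), some $q\ne0$ lies in $\operatorname{pos}U$ with probability at least $35^{-n}$. Observation 7 finishes the proof. ∎

### Proof of Theorem 2

Now the $u_i$ have a common law $\nu$, and $\mathbb Eu_iu_i^\top=I/n$. The expected squared distance from $u_i$ to any fixed $k$-dimensional subspace is therefore $(n-k)/n$. Let $\Gamma_k$ be the Gram determinant of $u_1,\dots,u_k$. Adding one vector at a time gives
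$$\mathbb E[D^2\mid u_1,\dots,u_k]=\Gamma_k\,\frac{(n-k)!}{n^{n-k}}. \tag{4}$$

In particular $\mathbb ED^2=\beta$, so $dQ=\beta^{-1}D^2\,d\nu^{\otimes n}$ defines a probability measure. It is the usual determinantal, or volume-sampling, measure. By (4) and symmetry, under $Q$ each $u_i$ still has law $\nu$. Each pair $(u_i,u_j)$ with $i\ne j$ has density $\frac n{n-1}(1-\langle u_i,u_j\rangle^2)$ with respect to $\nu\otimes\nu$.

Let $v,v'$ be independent with law $\nu$. Then
$$\sum_{i\ne j}\mathbb E_Q\langle u_i,u_j\rangle
=n^2\,\mathbb E\big[\langle v,v'\rangle-\langle v,v'\rangle^3\big]
=n^2\big(|\mathbb Ev|^2-|\mathbb Ev^{\otimes3}|^2\big)\le n^2|\mathbb Ev|^2.$$

Let $\lambda_1,\dots,\lambda_n$ now be absolute values of independent standard Gaussians, independent of $U$. Put $a=\mathbb E\lambda_1$ and $m=\mathbb E_Q\mathbb E_\lambda\,U\lambda=an\,\mathbb Ev$. Then
$$\mathbb E_Q\mathbb E_\lambda|U\lambda-m|^2
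=n+a^2\sum_{i\ne j}\mathbb E_Q\langle u_i,u_j\rangle-|m|^2\le n=\mathbb E|\lambda|^2. \tag{5}$$

Let $\gamma$ be the Gaussian measure with mean $m$ and covariance $I$. A change of variables gives
$$\gamma(\operatorname{pos}U)=\frac{D}{(2\pi)^{n/2}}\int_{\mathbb R_+^n}e^{-|Us-m|^2/2}\,ds
=2^{-n}D\;\mathbb E_\lambda\, e^{(|\lambda|^2-|U\lambda-m|^2)/2}.$$
Using $D\ge D^2$, then Jensen's inequality and (5), we get
$$\mathbb E\,\gamma(\operatorname{pos}U)\ge2^{-n}\beta\;\mathbb E_Q\mathbb E_\lambda\,e^{(|\lambda|^2-|U\lambda-m|^2)/2}\ge2^{-n}\beta.$$
So some $q\ne0$ lies in $\operatorname{pos}U$ with probability at least $2^{-n}\beta$. Observation 7 gives the first assertion.

To bound $b_d$, draw the $x_i$ uniformly from the given finite set. If there are repetitions, complete $\{x_1,\dots,x_n\}$ to an $n$-element subset uniformly at random. By symmetry the result is a uniformly distributed $n$-element subset. Its convex hull contains $\operatorname{conv}(x_1,\dots,x_n)$, so $b_d\ge2^{-n}\beta$. ∎

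## 5. The lower bound for Pach's constant

Put
$$\varepsilon=\frac1{4n},\qquad \tau=\frac{\beta}{3n\,(5n)^d\,\omega_d}.$$
We have $\beta\ge e^{-d}$, $n^d\le ed^d$ and $\omega_d\le(2\pi e/d)^{d/2}$. Since $5e\sqrt{2\pi e}<57$, it follows that $\tau\ge\frac1{9n}(57\sqrt d)^{-d}$. We show that $c_d\ge\tau$.

We first work in the setting of Section 3. Let $\nu_i$ be the law of $u_i$.

**Step 1: a partition that does not depend on $u_i$.** Fix $i$ and condition on the vectors $u_j$, $j\ne i$. Let $H$ be their span and $w$ a unit normal to $H$. Let $D_i\in(0,1]$ be the $d$-volume of the parallelepiped they generate, so that $D=D_i|\langle u_i,w\rangle|$.

Tile $H$ by the lattice translates of
$$\Big\{\sum_{j\ne i}s_ju_j:\ 0\le s_j<\varepsilon\Big\}.$$
A tile has volume $\varepsilon^dD_i$ and diameter at most $1/4$. Hence the number of tiles meeting the unit ball of $H$ is at most
$$\frac{(5/4)^d\omega_d}{\varepsilon^dD_i}=\frac{(5n)^d\omega_d}{D_i}.$$

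The *level* of a unit vector $z\notin H$ is the integer $k\ge0$ with $2^{-k-1}<|\langle z,w\rangle|\le2^{-k}$. Put $t(z)=2^{-k-1}/|\langle z,w\rangle|\in[\frac12,1)$. Then
$$t(z)z=\pm2^{-k-1}w+h(z),\qquad h(z)\in H,\quad|h(z)|\le1.$$
Partition $S^{n-1}\setminus H$ into *cells* according to the level, the sign, and the tile containing $h(z)$. There are at most $2(5n)^d\omega_d/D_i$ cells on each level.

**Step 2: all the vertices can lie in heavy cells.** Let $W_i$ be the cell containing $u_i$. If $u_i$ has level $k$, then $D^2\le4^{-k}D_i^2$. Since $u_i$ is independent of the partition,
$$\mathbb E\big[D^2\,\mathbf 1_{\{\nu_i(W_i)<\tau\}}\ \big|\ (u_j)_{j\ne i}\big]
\le\sum_{k\ge0}4^{-k}D_i^2\cdot\frac{2(5n)^d\omega_d}{D_i}\cdot\tau\le\frac{8\beta}{9n}.$$
Take expectations and sum over $i$. The total is at most $8\beta/9$, which is less than $\mathbb ED^2$ by (2). So there is an outcome with $D>0$ and $\nu_i(W_i)\ge\tau$ for all $i$. Fix this outcome.

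**Step 3: a common point.** Take arbitrary $z_i\in W_i$ for $i=1,\dots,n$. In the partition for the index $i$, the vector $t(z_i)z_i-t(u_i)u_i$ is a difference of two points of one tile. Dividing by $t(u_i)\ge\frac12$, we see that a positive multiple of $z_i$ has the form
$$z_i'=u_i+\sum_{j\ne i}M_{ji}u_j,\qquad |M_{ji}|\le2\varepsilon=\frac1{2n}.$$

Put $M_{ii}=0$. The matrix $M$ has norm less than $1/2$ as an operator on $\ell_\infty^n$. By the Neumann series, $\lambda=(I+M)^{-1}\mathbf 1$ satisfies $\|\lambda-\mathbf 1\|_\infty<1$, so its entries are positive. Moreover,
$$\sum_i\lambda_iz_i'=U(I+M)\lambda=U\mathbf 1.$$
Thus the nonzero vector $U\mathbf 1$ lies in $\operatorname{pos}(z_1,\dots,z_n)$ for every choice of the $z_i$.

The sets $F_i=u^{-1}(W_i)$ satisfy $\mathbb P(x_i\in F_i)\ge\tau$. By Observation 7, all simplices with one vertex in each $F_i$ have a common point.

**Step 4: finite sets.** Let $x_i$ be a uniform point of $X_i$ plus an independent uniform point of $rB$. Steps 1–3 give sets $F_i$ and a common point $p_r$. Let $Y_i^r$ consist of the points $x\in X_i$ for which $x+rB$ meets $F_i$. Then $|Y_i^r|\ge\tau N$.

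The points $p_r$ are bounded for $r\le1$. Along some sequence $r\to0$, each $Y_i^r$ is a fixed set $Y_i$ and $p_r$ converges to a point $p$. Every simplex with one vertex in each $Y_i$ is within distance $r$ of $p_r$, so it contains $p$. Hence $c_d\ge\tau$. ∎

## 6. Solid angles and the upper bound for Pach's constant

Let $f_1,\dots,f_n$ be linear functionals that span the dual of $\mathbb R^d$ and satisfy $\sum f_j=0$. Put
$$C_i=\{x:f_j(x)\ge0\text{ for all }j\ne i\}. \tag{6}$$
The vertex cones of any simplex, translated to the origin, have this form: take the linear parts of the barycentric coordinates. We prove the bound of Theorem 4 for every such family.

### Proof of Theorem 4

Any $d$ of the $f_j$ have the same absolute determinant $\Delta>0$. Let $V_i$ be the volume of $C_i\cap B$ and $y_i$ its centroid. The mean of $|x|$ over $C_i\cap B$ is $d/n$, so $|y_i|\le d/n$. For $j\ne i$ put $a_{ij}=f_j(y_i)>0$.

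The functional $\ell=\sum_{j\ne i}f_j/a_{ij}$ has mean $d$ over $C_i\cap B$. The simplex $C_i\cap\{\ell\le t\}$ has volume $t^d\prod_{j\ne i}a_{ij}/(d!\,\Delta)$, and $\ell$ has mean $td/n$ over it. Choose $t$ so that this volume is $V_i$. Among subsets of $C_i$ of a given volume, a sublevel set of $\ell$ minimizes the mean of $\ell$. So $t\le n$, that is,
$$V_i\le\frac{n^d}{d!\,\Delta}\prod_{j\ne i}a_{ij}. \tag{7}$$

The matrix $L=(-f_j(y_i))_{i,j}$ has off-diagonal entries $-a_{ij}$ and zero row sums. Let $L_r$ be the principal minor obtained by deleting row and column $r$. By the directed matrix-tree theorem, $L_r$ is the sum of $\prod_{i\to j}a_{ij}$ over the spanning trees on $\{1,\dots,n\}$ directed towards $r$.

There are $n^{n-1}=n^d$ rooted trees in all. By symmetry, each arc occurs in a fraction $1/n$ of them. The arithmetic–geometric mean inequality gives
$$n^d\Big(\prod_{i\ne j}a_{ij}\Big)^{1/n}\le\sum_rL_r=\Delta\sum_r\big|\det(y_i)_{i\ne r}\big|. \tag{8}$$
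By Cauchy–Schwarz, Cauchy–Binet and the arithmetic–geometric mean inequality for eigenvalues,
$$\sum_r\big|\det(y_i)_{i\ne r}\big|\le\sqrt n\,\det\Big(\sum_iy_iy_i^\top\Big)^{1/2}
\le\sqrt n\,\Big(\frac1d\sum_i|y_i|^2\Big)^{d/2}\le\sqrt n\,\Big(\frac dn\Big)^{d/2}. \tag{9}$$
Combining (7)–(9) yields $\big(\prod_iV_i\big)^{1/n}\le\omega_dR_d$. ∎

### Proof of the upper bound in Theorem 3

We use the example and the separation idea of [15] to show that $c_d\le2^dR_d$. This suffices, because Stirling's inequalities give $d!\,\omega_d\ge(2\pi d/e)^{d/2}$.

Fix $\eta>0$, and let each $X_i$ consist of $N$ independent uniform points of $B$. For large $N$ there is an outcome with the following two properties.

1. All $nN$ points are distinct and in general position. No $n$ hyperplanes spanned by pairwise disjoint $d$-element subsets have a common point.
2. For every $i$ and every intersection $P$ of $d$ closed half-spaces, $|X_i\cap P|\le\big(\operatorname{vol}(P\cap B)/\omega_d+\eta\big)N$.

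The first property holds almost surely. The second holds with probability tending to $1$, by the Vapnik–Chervonenkis uniform law of large numbers.

Suppose that $Y_i\subset X_i$, that $|Y_i|>d^2$ for all $i$, and that $p$ lies in every simplex with one vertex in each $Y_i$. Then $p\in B$. Take a maximal family of pairwise disjoint $d$-element subsets of $\bigcup Y_i$ whose affine hulls contain $p$. By property 1 it has at most $d$ members. Delete their points, at most $d^2$ in total, to obtain nonempty sets $Y_i'$. By maximality, $p$ is interior to every simplex with one vertex in each $Y_i'$.

Put $K_i=\operatorname{conv}(Y_i')-p$. When all vertices of a simplex but one are fixed, the positions of the last vertex for which $0$ is interior form a convex set. Replacing one vertex at a time, we find that $0$ is interior to $\operatorname{conv}(z_1,\dots,z_n)$ for all $z_i\in K_i$. Hence $0\notin\operatorname{conv}\bigcup_{i\ne j}K_i$ for each $j$. So there is a linear functional $f_j$ that is positive on every $K_i$ with $i\ne j$.

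Fix $z_i\in K_i$ and $\lambda_i>0$ with $\sum\lambda_iz_i=0$. The matrix with $(j,i)$ entry $\lambda_if_j(z_i)$ has positive off-diagonal entries and zero row sums. By the Perron–Frobenius theorem it has rank $d$ and a positive left null vector $(\pi_j)$. Thus the $f_j$ span the dual space. Since the $z_i$ span $\mathbb R^d$, we also have $\sum\pi_jf_j=0$.

Replace $f_j$ by $\pi_jf_j$ and define $C_i$ by (6). Then $Y_i'\subset p+C_i$ for all $i$. By the proof of Theorem 4, some $C_i$ has solid angle at most $R_d$. Since $B\subset p+2B$, property 2 gives
$$|Y_i|\le(2^dR_d+\eta)N+d^2$$
for this $i$. Letting $N\to\infty$ and then $\eta\to0$ gives $c_d\le2^dR_d$. ∎

## References

1. A. Akopyan, R. Karasev, *Bounding minimal solid angles of polytopes*, arXiv:1505.05263.
2. K. Ball, *Isometric problems in $\ell_p$ and sections of convex sets*, PhD thesis, Cambridge, 1986.
3. I. Bárány, *A generalization of Carathéodory's theorem*, Discrete Math. 40 (1982).
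4. I. Bárány, G. Kalai, *Helly-type problems*, Bull. Amer. Math. Soc. 59 (2022).
5. F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
6. E. Boros, Z. Füredi, *The number of triangles covering the center of an $n$-set*, Geom. Dedicata 17 (1984).
7. B. Bukh, J. Matoušek, G. Nivasch, *Stabbing simplices by points and flats*, Discrete Comput. Geom. 43 (2010).
8. J. Forster, *A linear lower bound on the unbounded error probabilistic communication complexity*, J. Comput. System Sci. 65 (2002).
9. J. Fox, M. Gromov, V. Lafforgue, A. Naor, J. Pach, *Overlap properties of geometric expanders*, J. Reine Angew. Math. 671 (2012).
10. J. Fox, J. Pach, A. Suk, *A polynomial regularity lemma for semialgebraic hypergraphs and its applications in geometry and property testing*, SIAM J. Comput. 45 (2016).
11. M. Gromov, *Singularities, expanders and topology of maps. Part 2*, Geom. Funct. Anal. 20 (2010).
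12. L. Gurvits, *The van der Waerden conjecture for mixed discriminants*, Adv. Math. 200 (2006).
13. Z. Jiang, *A slight improvement to the colored Bárány's theorem*, Electron. J. Combin. 21(4) (2014).
14. R. Karasev, *A simpler proof of the Boros–Füredi–Bárány–Pach–Gromov theorem*, Discrete Comput. Geom. 47 (2012).
15. R. Karasev, J. Kynčl, P. Paták, Z. Patáková, M. Tancer, *Bounds for Pach's selection theorem and for the minimum solid angle in a simplex*, Discrete Comput. Geom. 54 (2015).
16. D. Král', L. Mach, J.-S. Sereni, *A new lower bound based on Gromov's method of selecting heavily covered points*, Discrete Comput. Geom. 48 (2012).
17. J. Lehec, *On the Yao–Yao partition theorem*, Arch. Math. 92 (2009), 366–376; arXiv:1011.2123.
18. J. Lehec, *Partitions and functional Santaló inequalities*, Arch. Math. 92 (2009), 89–94.
19. J. Matoušek, U. Wagner, *On Gromov's method of selecting heavily covered points*, Discrete Comput. Geom. 52 (2014).
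20. S. Nakamura, H. Tsuji, *Hypercontractivity beyond Nelson's time and its applications to Blaschke–Santaló inequality and inverse Santaló inequality*, arXiv:2212.02866.
21. J. Pach, *A Tverberg-type result on multicolored simplices*, Comput. Geom. 10 (1998).
22. D. Tyler, *A distribution-free M-estimator of multivariate scatter*, Ann. Statist. 15 (1987).
23. A. C. Yao, F. F. Yao, *A general approach to $d$-dimensional geometric queries*, Proc. 17th ACM STOC (1985).
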